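\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\Prob}{\mathbf{P}}
\DeclareMathOperator{\cyc}{cyc}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\title{Extremal Eigenvalues of Non-Hermitian Random Band Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an $N\times N$ block band matrix with independent complex Gaussian entries and bandwidth $W$. For $\log N\ll W\le N^{o(1)}$ we prove that its spectral radius and the largest real part of its eigenvalues have Gumbel fluctuations. Both exceed $1$ by an explicit multiple of $(\log N/W)^{2/3}$, a scale that does not occur for mean field matrices. For $W$ up to a small power of $N$ the Gumbel law holds outside a sparse set of sizes. For all $W\gg\log N$ we bound the spectral radius by $1+O\bigl((\log N/W)^{2/3}+(\log N/N)^{1/2}\bigr)$. The proof uses no formula for the correlation functions. It rests on an analogue of Ehrhard's inequality for plurisubharmonic functions, which applies to every complex Gaussian matrix and turns large deviation estimates into sharp tail ratios.
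\end{abstract}
\maketitle

\section{Introduction}

Band matrices are the standard model of a random system whose components interact only with their neighbours in space. We consider the non-Hermitian Gaussian version with $L\ge3$ blocks of size $W$, placed on the circle $\Z/L\Z$. The matrix $X=(X_{ab})$ has dimension $N=LW$. Its entries are independent centred circular complex Gaussians, and those in the block $X_{ab}$ have variance $S_{ab}/W$, where
\[
S_{aa}=1-\sigma^2,\qquad S_{a,a\pm1}=\sigma^2/2,\qquad S_{ab}=0\ \text{ otherwise}.
\]
The parameter $\sigma\in(0,1)$ is fixed. For $\sigma^2=2/3$ all nonzero entries have the same variance. We write $\rho(X)$ for the spectral radius, and throughout the paper
\[
\psi(X)\quad\text{denotes either}\quad\rho(X)\quad\text{or}\quad\max\Re\Spec(X).
\]

For mean field matrices these two quantities are well understood. In the Ginibre ensemble they satisfy
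\[
\psi\stackrel{\mathrm d}{=}1+\sqrt{\frac{\gamma_N}{4N}}+\frac{G_N}{\sqrt{4N\gamma_N}},
\]
where $\gamma_N\asymp\log N$ is explicit and $G_N$ is asymptotically Gumbel. For the spectral radius this is due to Rider \cite{R} and Rider and Sinclair \cite{RS}. For the real part it is due to Bender \cite{Be} and Akemann and Phillips \cite{AP}, and Cipolloni, Erd\H{o}s, Schr\"oder and Xu \cite{CESX} gave a short proof with an effective error term. The location of the rightmost eigenvalue for general i.i.d.\ entries was found in \cite{CESX2}, and the Gumbel law for complex i.i.d.\ entries was proved in \cite{CEX}.

Much less is known for band matrices. There are no outliers at a fixed distance from the unit disc once $W$ exceeds a power of $\log N$, and the available upper bounds on $\rho(X)-1$ reach the scale $W^{-1/2}$, up to logarithms \cite{BBK,H1,H2}. Correlations of characteristic polynomials were analysed in \cite{SS}. To our knowledge neither the order of $\rho(X)-1$ nor its limit law has been determined for any band with $W=N^{o(1)}$. In the Hermitian case the edge scale was found by Sodin \cite{So}.

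In this paper we show that narrow bands obey a Gumbel law on a new scale. Set
\begin{equation}\label{Idef}
I(\delta):=\frac{16}{3}\sigma W\delta^{3/2},\qquad \delta_N:=\Bigl(\frac{3\log N}{16\sigma W}\Bigr)^{2/3},
\end{equation}
so that $I(\delta_N)=\log N$.

\begin{theorem}[Gumbel distribution]\label{thm gumbel}
Suppose that $W/\log N\to\infty$ and $\log W/\log N\to0$. There are deterministic numbers $t_N=1+(1+o(1))\delta_N$ such that, for every $x\in\R$,
\[
\Prob\Bigl(\psi(X)\le t_N+\frac{2\delta_N}{3\log N}\,x\Bigr)\longrightarrow\exp(-e^{-x}).
\]
\end{theorem}

The centring $t_N$ is defined as a quantile, and it depends on which of the two statistics is chosen. The result extends to polynomial bandwidths if a few sizes are omitted.

\begin{theorem}[Polynomial bandwidth]\label{thm poly}
There is a constant $C_0=C_0(\sigma)$ with the following properties.
\begin{enumerate}
\item If $N\to\infty$ and $C_0\log N\le W\le N^{1/C_0}$, then $\delta_N/2\le\psi(X)-1\le2\delta_N$ with probability tending to one.
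\item For every $\eps>0$ there is $C_\eps$ such that the following holds. Let $W\ge C_\eps$ and $C_0\log W\le M\le W/(2C_0)$. For all $N$ with $\log N\in[M,2M]$, except when $\log N$ lies in a union of at most $C_\eps$ intervals of length one, there are $t\in\R$ and $s\asymp\delta_N/\log N$ with
\[
\sup_{x\in\R}\bigl|\Prob(\psi(X)\le t+sx)-\exp(-e^{-x})\bigr|\le\eps .
\]
\end{enumerate}
\end{theorem}

One reason to study $\max\Re\Spec(X)$ is May's stability problem \cite{May}. The system $\dot{\mathbf u}=(gX-1)\mathbf u$ with $g>0$ is asymptotically stable exactly when $g\max\Re\Spec(X)<1$. For a community spread over a ring of $L$ patches with $W$ agents each, Theorem~\ref{thm gumbel} gives the location, the width and the shape of the transition to instability.

The exponent $2/3$ has a simple explanation. An eigenvalue at distance $\delta$ outside the unit circle is created by closed paths of length about $1/\delta$. These paths diffuse over $\delta^{-1/2}$ blocks. They gain enough weight if the effective variance in that region exceeds its mean by a fraction of order $\delta$. The region contains $W\delta^{-1/2}$ sites, so the cost is of order $W\delta^{-1/2}\cdot\delta^2$. This is the mechanism behind the Lifshitz tail of the Schr\"odinger operator with white noise potential \cite{FL}, whose ground state also has Gumbel fluctuations \cite{McK}. Our next result makes the picture precise and covers wide bands as well. If $B$ is an arc of the circle, or the whole circle, we write $X_B=(X_{ab})_{a,b\in B}$.

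\begin{theorem}[Upper tail]\label{thm tail}
\leavevmode
\begin{enumerate}
\item There is $C=C(\sigma)$ such that, whenever $W\ge C\log N$,
\[
\Prob\Bigl(\rho(X)>1+C\Bigl(\frac{\log N}{W}\Bigr)^{2/3}+C\Bigl(\frac{\log N}{N}\Bigr)^{1/2}\Bigr)\le\frac1N .
\]
\item Let $B$ consist of $\ell$ blocks. If $\delta\to0$, $\ell^2\delta\to\infty$ and $W\delta^{3/2}/\log(\ell W)\to\infty$, then
\[
\log\Prob\bigl(\psi(X_B)>1+\delta\bigr)=-(1+o(1))\,I(\delta).
\]
\end{enumerate}
\end{theorem}

The two terms in the first bound cross at $W=N^{3/4}$, up to logarithms. We expect that this is the threshold between the localized regime studied here and Ginibre behaviour. We do not prove this: for $W>N^{1/C_0}$ we have no matching lower bound on the typical value of $\rho(X)$. We also do not treat real or non-Gaussian entries, or the joint law of several extreme eigenvalues.

We now describe the proof. As for random Schr\"odinger operators, we compare $\psi(X)$ with a maximum over independent boxes. A Gumbel law then requires the ratio of the tail probabilities of one box at two points that are only $\delta_N/\log N$ apart. Theorem~\ref{thm tail} is far too rough for this, since it determines each probability only up to a factor $N^{o(1)}$. The missing regularity comes from the following general inequality. Let
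\begin{equation}\label{Fdef}
F(v):=\int_{-\infty}^v\exp(-e^{-u})\,du=\E(v-G)_+,
\end{equation}
where $G$ is a standard Gumbel variable. This is an increasing bijection from $\R$ onto $(0,\infty)$.

\begin{theorem}[Convexity of the tail]\label{thm convex}
Let $\xi$ be a standard complex Gaussian vector in $\C^D$. Let $f\colon\C^D\to\R$ be continuous and plurisubharmonic, with $|f(x)|\le C(1+|x|)$. Then the function
\[
t\longmapsto F^{-1}\bigl(\E F(f(\xi)-t)\bigr)
\]
is convex on $\R$.
\end{theorem}

Since $F^{-1}(p)\approx-\log\log(1/p)$ for small $p$, the theorem says roughly that $\log\log(1/\Prob(f>t))$ is concave. A concave function is determined together with its derivative by its leading asymptotics, and the derivative is what we need. By Vesentini's theorem \cite{V}, $\log\rho$ is a plurisubharmonic function of the matrix. Hence so are $\rho(X)$ and $\max\Re\Spec(X)=\log\rho(e^X)$, and Theorem~\ref{thm convex} applies to complex Gaussian matrices with any mean and covariance.

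For convex functions of a real Gaussian vector, Ehrhard's inequality \cite{Eh} plays the same role, but the spectral radius is not convex. Our proof follows the heat flow approach of Borell \cite{Bo}; see \cite{IST} for the notions of concavity that the heat flow preserves. The search for such an inequality was guided by Chen's convexity theorem for Gaussian moment generating functions \cite{Ch} and by Cordero-Erausquin's inequality for dilates of circled pseudoconvex sets \cite{CE}. We have not found Theorem~\ref{thm convex} in the literature. The exponent in our moment estimates is the familiar one for self-intersection local times of a one-dimensional random walk \cite{XC}.

The proof also gives information on eigenvectors. In the mean field case even the extreme eigenvectors are delocalized, as is pointed out in \cite{CESX}. Here they are not. Section~\ref{sec loc} shows that all eigenvectors with $|\lambda|\ge1+\frac34\delta_N$ decay exponentially away from a set of blocks of density at most $N^{-3/5}$.

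\subsection*{Notation}
Constants $c,C$ and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $\sigma$. Theorem~\ref{thm tail}(2) and Proposition~\ref{prop moments} below concern arbitrary sequences of parameters. They therefore hold with $o(1)$ replaced by $\eps$ as soon as the quantities required to be large (small) are larger than $C_\eps$ (smaller than $1/C_\eps$). We use the standard bound $\Prob(\|X_{ab}\|>2+y)\le e^{-cWy^2}$. It implies $\E\|X\|^p\le C_p$ when $W\ge\log N$.

\section{Scaling limit}\label{sec limit}

In this section we deduce Theorems~\ref{thm gumbel} and~\ref{thm poly} from Theorems~\ref{thm tail} and~\ref{thm convex} and from one further estimate. We assume that $N$ is large and that
\begin{equation}\label{regime}
C_0\log W\le\log N\le W/C_0
\end{equation}
for a large constant $C_0$. Put $\ell:=W^{13}$ and $m:=\lfloor L/\ell\rfloor$. Let $B_1,\dots,B_m$ be consecutive disjoint arcs of $\ell$ blocks each, which we call boxes.

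\begin{proposition}\label{prop loc}
If $C_0$ is large enough, then
\[
\E\Bigl|\psi(X)-\max_{i\le m}\psi(X_{B_i})\Bigr|\lesssim W^{-2}.
\]
\end{proposition}

This is proved in Section~\ref{sec loc}.

\begin{proof}[Proof of Theorems~\ref{thm gumbel} and~\ref{thm poly}]
Let $G_1,\dots,G_m$ be independent standard Gumbel variables, independent of $X$, and set $\psi_i:=\psi(X_{B_i})-W^{-3}G_i$. The $\psi_i$ are i.i.d., and their law depends on $W$ but not on $N$. Since $\E\max_i|G_i|\lesssim\log N\le W$, Proposition~\ref{prop loc} gives
\begin{equation}\label{maxapprox}
\E\bigl|\psi(X)-\max_i\psi_i\bigr|\lesssim W^{-2}.
\end{equation}

\emph{Step 1: a formula for the tail.} Define $w(t)>0$ by
\[
F(-\log w(t))=\Phi(t):=\E F\bigl(W^3(\psi(X_{B_1})-t)\bigr)=W^3\E(\psi_1-t)_+ .
\]
By Theorem~\ref{thm convex}, $\log w$ is concave. Hence $h:=w'/w$ is positive and nonincreasing. Differentiating the definition gives $e^{-w}h=W^3\Prob(\psi_1>t)$, that is,
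\begin{equation}\label{tau}
\tau(t):=-\log\Prob(\psi_1>t)=w(t)-\log h(t)+3\log W .
\end{equation}
Both $w$ and $-\log h$ are nondecreasing. The increments of each are therefore bounded by those of $\tau$.

\emph{Step 2: the size of $w$.} Let $C_0\log W\le M\le W/C_0$, and define $\delta$ by $I(\delta)=M$. We claim that for any $\eps_0>0$, if $C_0$ and $W$ are large enough, then
\begin{equation}\label{wsize}
|w(1+y\delta)-y^{3/2}M|\le\eps_0M\qquad\text{for }y\in[1/16,16].
\end{equation}
Indeed, $\Phi(t)\ge F(0)\Prob(\psi(X_{B_1})>t)$. On the other hand, $F(v)\le1+v_+$ and H\"older's inequality give, for $|t|\le2$ and every $p>1$,
\[
\Phi(t)\le F(-W)+C_pW^3\Prob\bigl(\psi(X_{B_1})>t-W^{-2}\bigr)^{1-1/p}.
\]
Here $F(-W)\le\exp(-e^W)$ and $W^{-2}\ll\delta$. Moreover $\log F(-\log w)=-w+O(\log w)$ for $w\ge2$. So \eqref{wsize} follows from Theorem~\ref{thm tail}(2).

Take $\eps_0\le10^{-3}$. Then \eqref{wsize} and the concavity of $\log w$ imply
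\begin{equation}\label{hsize}
h(1+y\delta)\asymp\delta^{-1},\qquad \tau(1+y\delta)=w(1+y\delta)+O(\log W)\qquad\text{for }y\in[1/4,4].
\end{equation}
In particular $\tau$ takes every value in $[M/4,4M]$ on this range. Note also that $\log m=\log N-14\log W+O(1)$.

For $M=\log N$, these estimates show that $me^{-\tau(1+y\delta_N)}$ tends to infinity at $y=0.6$ and to zero at $y=1.5$. With \eqref{maxapprox}, this proves Theorem~\ref{thm poly}(1).

\emph{Step 3: the Gumbel approximation.} Let $\log N\in[M,2M]$. Define $t_0$ by $\tau(t_0)=\log m$, and put
\[
s:=\frac1{w'(t_0)}=\frac1{h(t_0)w(t_0)}\asymp\frac\delta M .
\]
Fix a large $K$ and a small $\eps_1$, and suppose that
\begin{equation}\label{regular}
\log h\ \text{ varies by at most }\eps_1\text{ on the interval }\{t:|\tau(t)-\log m|\le K\}.
\end{equation}
On this interval $w=w(t_0)+O(K)$, so $w'=hw=s^{-1}(1+O(\eps_1+K/M))$. By \eqref{tau},
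\[
\tau(t_0+sx)=\log m+x+O(K\eps_1+K^2/M)\qquad\text{for }|x|\le K/2,
\]
provided the error term is small. Now $\Prob(\max_i\psi_i\le t)=(1-e^{-\tau(t)})^m$. Also $s\gtrsim W^{-1}$, so by \eqref{maxapprox} the variables $\psi(X)$ and $\max_i\psi_i$ differ by at most $sW^{-1/2}$, except with probability $O(W^{-1/2})$. Using monotonicity in $x$ for $|x|>K/2$, we obtain
\begin{equation}\label{kolm}
\sup_x\bigl|\Prob(\psi(X)\le t_0+sx)-\exp(-e^{-x})\bigr|\lesssim K\eps_1+\frac{K^2}M+e^{-K/2}+W^{-1/2}.
\end{equation}

\emph{Step 4: verification of \eqref{regular}.} In the setting of Theorem~\ref{thm gumbel} take $M=\log N$. Then \eqref{wsize} holds with $\eps_0\to0$. The concave functions $y\mapsto\log w(1+y\delta_N)-\log\log N$ thus converge to $\frac32\log y$ on $[1/16,16]$. Their derivatives converge uniformly on $[1/4,4]$:
\[
\delta_Nh(1+y\delta_N)\longrightarrow\frac3{2y}.
\]
By \eqref{wsize} and \eqref{hsize}, the interval in \eqref{regular} corresponds to $y=1+o(1)$. Hence \eqref{regular} holds for any fixed $K,\eps_1$ and large $N$. Moreover $t_0=1+(1+o(1))\delta_N$ and $s=(1+o(1))\,2\delta_N/(3\log N)$. Theorem~\ref{thm gumbel} follows from \eqref{kolm}.

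For Theorem~\ref{thm poly}(2), regard $\log h$ as a monotone function of $\tau\in[M/4,4M]$. By \eqref{hsize} its total variation is $O(1)$. There are therefore only $O(1/\eps_1)$ values of $\log m\in[M/2,2M]$, mutually more than $2K$ apart, at which \eqref{regular} fails. So all exceptional values of $\log m$, and hence of $\log N$, are covered by $O(K/\eps_1)$ unit intervals. Choose first $K$, then $\eps_1$, and then $W$ so that the bound in \eqref{kolm} is below $\eps$.
\end{proof}

\section{Convexity of the tail}

\begin{proof}[Proof of Theorem~\ref{thm convex}]
Write $y=(x,\zeta)\in\C^D\times\C$. Let $\Psi(y)$ be continuous and plurisubharmonic with $|\Psi(y)|\le C(1+|y|)$. We show that
\[
v(s,y):=F^{-1}\bigl(\E F(\Psi(x+\sqrt s\,\xi,\zeta))\bigr)
\]
is plurisubharmonic in $y$ for $0\le s\le1$. This suffices. For $\Psi=f(x)-\Re\zeta$, the function $v(1,0,\zeta)$ is then subharmonic and depends only on $\Re\zeta$, so it is convex.

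We may assume that $\Psi$ is smooth and bounded below, and that its derivatives of all positive orders are bounded. To see this, mollify $\Psi$, take the maximum with $C'|y|-R$ for a large constant $C'$, and mollify again. The result is plurisubharmonic and has these properties. As $R\to\infty$ and the mollification is removed, it converges to $\Psi$ locally uniformly, with a uniform linear growth bound. The functions $v$ then converge locally uniformly as well.

On any half line $[-R,\infty)$ the function $F'$ is bounded below by a positive constant, and all derivatives of $F$ of positive order are bounded. Hence $v$ is smooth and bounded below, and its derivatives of positive order are bounded. The function $F(v)$ solves the heat equation in $x$, and $F''/F'=e^{-v}$. Therefore
\begin{equation}\label{pde}
\partial_sv=\sum_{j=1}^Dv_{j\bar j}+e^{-v}\sum_{j=1}^D|v_j|^2,
\end{equation}
where the subscripts $j$ and $\bar j$ denote $\partial/\partial x_j$ and $\partial/\partial\bar x_j$. For a unit vector $a\in\C^{D+1}$, let the subscripts $a$ and $\bar a$ denote the holomorphic and antiholomorphic derivatives in that direction. Set $\Theta:=v_{a\bar a}$. Differentiating \eqref{pde} gives
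\begin{equation}\label{levi}
\begin{split}
\partial_s\Theta=\sum_j\Theta_{j\bar j}+e^{-v}\sum_j\Bigl[&|v_{ja}-v_av_j|^2+|v_{j\bar a}|^2-\Theta|v_j|^2\\
&+2\Re(\Theta_jv_{\bar j})-2\Re(v_av_{j\bar a}v_{\bar j})\Bigr].
\end{split}
\end{equation}
The first term in the bracket is a perfect square because of the choice of $F$.

Let $\mu(s,y):=\eps e^{\Gamma s}(1+|y|^2)^{1/2}$ with $\eps,\Gamma>0$. The function $\Theta+\mu$ is positive at $s=0$. Since $\Theta$ is bounded, it is also positive for large $|y|$. Suppose that it vanishes for some $s\le1$. Take the smallest such $s$, with corresponding $y$ and $a$. Then $a$ is an eigenvector of the complex Hessian of $v$ with eigenvalue $\Theta=-\mu$, so $|v_{j\bar a}|\le\mu$. Since $y$ is a minimum point and $s$ is the first time, we also have
\[
|\Theta_j|\le\mu,\qquad\sum_j\Theta_{j\bar j}\ge-C\mu,\qquad\partial_s\Theta\le-\Gamma\mu .
\]
Dropping the two squares in \eqref{levi} gives $\partial_s\Theta\ge-C''\mu$. Here $C''$ depends only on $D$, $\sup e^{-v}$ and $\sup|\nabla v|$. For $\Gamma>C''$ this is a contradiction. Thus $\Theta+\mu>0$ everywhere, and letting $\eps\to0$ gives $\Theta\ge0$.
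\end{proof}

\section{Moments and the upper tail}

In this section $B$ is an arc or the whole circle, $\ell$ is its number of blocks, and $S_B=(S_{ab})_{a,b\in B}$. We write
\[
\Lambda=\Lambda(k):=\frac{k^3}{24\sigma^2W^2}.
\]
The functions $\Lambda$ and $I$ are Legendre dual: $\Lambda(k)=\sup_{\delta>0}(2k\delta-I(\delta))$, and the supremum is attained when $k=4\sigma W\sqrt\delta$.

\begin{proposition}\label{prop moments}
Suppose that $k/W\to0$, $\ell k/W\to\infty$ and $\Lambda/\log(\ell W)\to\infty$. Then
\begin{equation}\label{upper}
\E\|X_J^k\|_{\HS}^2\le e^{(1+o(1))\Lambda}
\end{equation}
for $J=B$, and uniformly for all arcs $J\subset B$. If $k$ is even, then also
\begin{equation}\label{lower}
\E|\Tr X_B^k|^2\ge e^{(1-o(1))\Lambda}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm tail}(2)]
Write $\rho=\rho(X_B)$. We have $(\ell W)^{-2}|\Tr X_B^k|^2\le\rho^{2k}\le\|X_B^k\|_{\HS}^2$. Proposition~\ref{prop moments} thus gives $\log\E\rho^{2k}=(1+o(1))\Lambda(k)$ for even $k\asymp W\sqrt\delta$. Nearby real exponents are covered by the monotonicity of $L^p$ norms. Hence, for every $\theta>0$,
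\[
\frac1{I(\delta)}\log\E\exp\Bigl(\theta I(\delta)\frac{\log\rho}\delta\Bigr)\longrightarrow\frac4{27}\theta^3 .
\]
The limit is differentiable and strictly convex, and its Legendre transform is $y^{3/2}$. The G\"artner--Ellis argument \cite[Section~2.3]{DZ}, which for upper tails uses only $\theta>0$, gives
\[
\log\Prob(\log\rho>y\delta)=-(y^{3/2}+o(1))I(\delta)\qquad\text{for all }y>0 .
\]
This proves the claim for the spectral radius.

For the real part, use $\max\Re\Spec(X_B)\le\rho$ in one direction. In the other, $e^{\mathrm i\phi}X_B$ has the same law as $X_B$, so for small fixed $\eps>0$
\[
\Prob\bigl(\max\Re\Spec(X_B)>1+\delta\bigr)\gtrsim\sqrt{\eps\delta}\;\Prob\bigl(\rho>1+(1+\eps)\delta\bigr).
\]
The prefactor is negligible because $\log(1/\delta)\le\log W=o(I(\delta))$.
\end{proof}

To prove Proposition~\ref{prop moments} we compare $X$ with a Hermitian operator. For $\alpha\in\{1,2\}$, let $g_{ai}$ be independent standard complex Gaussian vectors in $\C^\alpha$. Define
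\[
T_a:=\frac1W\sum_{i=1}^Wg_{ai}g_{ai}^*,\qquad T:=\bigoplus_{a\in B}T_a,\qquad H_B:=T^{1/2}(S_B\otimes1)T^{1/2}.
\]
If $J\subset B$ is an arc, then $H_J$ is a compression of $H_B$, so $\|H_J\|\le\|H_B\|$. Likewise, the operator of an arc with $\ell$ blocks is a compression of that of a circle with $\ell+1$ blocks. It is thus enough to bound the norm on a circle.

\begin{lemma}\label{lem anderson}
Let $H$ be the operator of a circle with $\ell\ge3$ blocks, and let $\alpha\in\{1,2\}$. For all $\kappa>0$,
\begin{equation}\label{crude}
\Prob(\|H\|>1+\kappa)\le C\ell e^{-c\varphi(\kappa)},\qquad\varphi(\kappa):=W\min\{\ell\kappa^2,\kappa^{3/2},\kappa\}.
\end{equation}
If $\kappa\to0$, $\ell^2\kappa\to\infty$ and $W\kappa^{3/2}/\log(\ell W)\to\infty$, then
\begin{equation}\label{sharp}
\log\Prob(\|H\|>1+\kappa)\le-(1-o(1))\,I(\kappa/2).
\end{equation}
\end{lemma}

\begin{proof}[Proof of \eqref{upper} and of Theorem~\ref{thm tail}(1)]
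Expand $\E\|X_J^k\|_{\HS}^2$ by Wick's formula. A term is given by a path $i_0,\dots,i_k$ of sites, together with a reordering of its $k$ edges into another path starting at $i_0$. Such a reordering is determined by the order in which the edges leaving each site are used. If $n_i$ edges leave the site $i$, there are at most $\prod_in_i!$ reorderings. This product equals $\E\prod_{j<k}|g_{i_j}|^2$ for independent standard complex Gaussians $g_i$. Summing over the sites within each block gives, with $\alpha=1$,
\begin{equation}\label{domination}
\E\|X_J^k\|_{\HS}^2\le W\E\langle\mathbf 1,(TS_J)^k\mathbf 1\rangle\lesssim|J|\,W\E\|H_J\|^k .
\end{equation}
In the last step we used $(TS_J)^k=T^{1/2}H_J^{k-1}T^{1/2}S_J$ and $(1-\sigma^2)T_a\le\|H_J\|$.

For every $\kappa_0>0$,
\begin{equation}\label{layer}
\E\|H\|^k\le e^{k\kappa_0}+\int_{\kappa_0}^\infty ke^{k\kappa}\Prob(\|H\|>1+\kappa)\,d\kappa .
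\end{equation}
Assume the hypotheses of Proposition~\ref{prop moments}, and take $\kappa_0=\eps(k/W)^2$, so that $k\kappa_0=O(\eps\Lambda)$. For $\kappa\le\eps^{-1}(k/W)^2$ we use \eqref{sharp} and $k\kappa-I(\kappa/2)\le\Lambda$. For larger $\kappa$ we have $c\varphi(\kappa)\ge2k\kappa$ if $\eps$ is small, so by \eqref{crude} this range contributes $O(\ell)$. Hence
\begin{equation}\label{Hmoment}
\E\|H_B\|^k\le e^{(1+o(1))\Lambda}\qquad\text{for }\alpha=1,2 .
\end{equation}
Together with \eqref{domination} this proves \eqref{upper}.

For Theorem~\ref{thm tail}(1) let $\ell=L$ and
\[
\kappa_0=C_1\bigl[(\log N/W)^{2/3}+(\log N/N)^{1/2}\bigr],\qquad k=\lfloor c\varphi(\kappa_0)/(2\kappa_0)\rfloor,
\]
with $c$ from \eqref{crude} and $C_1$ large. We have $\kappa_0\le1$ if $W/\log N$ is large enough, and then $\varphi(\kappa_0)\ge C_1^{3/2}\log N$. Since $\varphi(\kappa)/\kappa$ is nondecreasing, $c\varphi(\kappa)\ge2k\kappa$ for all $\kappa\ge\kappa_0$. So \eqref{domination} and \eqref{layer} give $\E\rho(X)^{2k}\lesssim N^2e^{k\kappa_0}$. By Markov's inequality, $\Prob(\rho(X)>e^{\kappa_0})\le CN^2e^{-k\kappa_0}\le N^{-1}$ for large $C_1$.
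\end{proof}

The bound \eqref{domination} counts all ways of reconnecting a path at its self-intersections. In the trace only those that produce a single loop contribute. The next proof shows that this restriction does not change the exponent.

\begin{proof}[Proof of \eqref{lower}]
For a closed walk $\gamma=(\gamma_j)_{j\in\Z/k\Z}$ in $B$, let $S(\gamma):=\prod_jS_{\gamma_j\gamma_{j+1}}$, and let $n_b$ be the number of visits to $b$. Let $\Pi(\gamma)$ be the group of permutations $\pi$ of $\Z/k\Z$ with $\gamma_{\pi(j)}=\gamma_j$ for all $j$. Write $\omega$ for the shift $j\mapsto j+1$, $\cyc(\pi)$ for the number of cycles of $\pi$, and $|\pi|:=k-\cyc(\pi)$. For $\alpha>0$ put
\[
Z_\gamma(\alpha):=\sum_{\pi\in\Pi(\gamma)}W^{-|\pi|}\alpha^{\cyc(\pi\omega)},\qquad
Z_\gamma^*:=\sum_{\substack{\pi\in\Pi(\gamma)\\ \cyc(\pi\omega)=1}}W^{-|\pi|}.
\]
Wick's formula gives
\begin{equation}\label{wick}
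\E|\Tr X_B^k|^2=k\sum_\gamma S(\gamma)Z_\gamma^*,\qquad\sum_\gamma S(\gamma)Z_\gamma(2)=\E\Tr H_B^k\le e^{(1+o(1))\Lambda},
\end{equation}
where $H_B$ is the operator with $\alpha=2$ and the last bound follows from \eqref{Hmoment}. To see the first identity, note that a pairing lists the edges of the first trace in a cyclic order $\pi\omega$, with $k$ choices of the starting edge. It forces the sites at times $j$ and $\pi(j)$ to coincide, and the sum over sites contributes $W^{\cyc(\pi)-k}$. The second identity is the usual moment formula for complex Wishart matrices. We will also use
\begin{equation}\label{stirling}
\sum_{\pi\in\Pi(\gamma)}x^{|\pi|}=\prod_b\prod_{0\le j<n_b}(1+jx).
\end{equation}

\emph{Step 1: merging loops.} Suppose that $\pi\omega$ has $p>1$ cycles. They cannot all be invariant under $\pi$, since they would then be invariant under $\omega$. So there is $j$ such that $j$ and $\pi(j)$ lie in different cycles of $\pi\omega$. Multiply $\pi$ on the left by the transposition of $j$ and $\pi(j)$, which belongs to $\Pi(\gamma)$. This lowers both $|\pi|$ and $\cyc(\pi\omega)$ by one. Iterating, we can write $\pi=\pi'\pi_0$ with $\pi',\pi_0\in\Pi(\gamma)$ and
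\[
\cyc(\pi_0\omega)=1,\qquad|\pi'|=p-1,\qquad|\pi|=|\pi'|+|\pi_0| .
\]
For $0<\alpha<1/2$ and $k\le W$, it follows from \eqref{stirling} that
\begin{equation}\label{merge}
Z_\gamma(\alpha)\le Z_\gamma^*\prod_b\prod_{j<n_b}\Bigl(1+\frac{\alpha j}W\Bigr)\le Z_\gamma^*\,Z_\gamma(1)^{2\alpha}.
\end{equation}
Here we used $1+\alpha y\le(1+y)^{2\alpha}$ for $y\in[0,1]$.

\emph{Step 2: interpolation.} Choose $\theta\in(0,1)$ with $\alpha^\theta2^{1-\theta}=1$. H\"older's inequality gives $Z_\gamma(1)\le Z_\gamma(\alpha)^\theta Z_\gamma(2)^{1-\theta}$. Insert \eqref{merge}, set $q:=1-2\alpha\theta$, and apply H\"older's inequality to the sum over $\gamma$. We obtain
\begin{equation}\label{holder}
\sum_\gamma S(\gamma)Z_\gamma(1)^q\le\Bigl(\sum_\gamma S(\gamma)Z_\gamma^*\Bigr)^\theta\Bigl(\sum_\gamma S(\gamma)Z_\gamma(2)\Bigr)^{1-\theta}.
\end{equation}

\emph{Step 3: a lower bound on the left side.} Let $q':=q(1-k/W)$. By \eqref{stirling}, for any real vector $v=(v_b)$,
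\[
q\log Z_\gamma(1)\ge\frac{q'}{2W}\sum_bn_b^2-1\ge\sum_bn_bv_b-\frac W{2q'}\|v\|_2^2-1 .
\]
As $k$ is even, the Rayleigh principle gives, for any real unit vector $u$ with $\langle u,S_Bu\rangle>0$,
\[
\sum_\gamma S(\gamma)e^{\sum_bn_bv_b}=\Tr\bigl(e^{v/2}S_Be^{v/2}\bigr)^k\ge\Bigl(\frac{\langle u,S_Bu\rangle}{\langle u,e^{-v}u\rangle}\Bigr)^k .
\]
Let $\phi\in C_c^\infty(\R)$ with $\int\phi^2=1$, and put $R:=W/k$, so that $1\ll R\ll\ell$. Counting blocks from the middle of $B$, take $u_b$ proportional to $\phi(b/R)$ and $v_b=q'R^{-2}\phi(b/R)^2$. This yields
\[
\log\sum_\gamma S(\gamma)Z_\gamma(1)^q\ge\frac{k^3}{W^2}\Bigl(\frac q2\int\phi^4-\frac{\sigma^2}2\int(\phi')^2-o(1)\Bigr).
\]
For $\phi(x)=\sqrt{\beta/2}\,\operatorname{sech}(\beta x)$ we have $\int\phi^4=\beta/3$ and $\int(\phi')^2=\beta^2/3$. Approximating this function, with $\beta=q/(2\sigma^2)$, makes the right side $(q^2-o(1))\Lambda$.

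Combining this with \eqref{wick} and \eqref{holder}, and using $q^2\ge1-4\alpha\theta$, we get
\[
\log\sum_\gamma S(\gamma)Z_\gamma^*\ge\frac{q^2-(1-\theta)-o(1)}\theta\,\Lambda\ge(1-4\alpha-o(1))\Lambda .
\]
Since $\alpha>0$ can be arbitrarily small, \eqref{lower} follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem anderson}]
Write $V_a:=T_a-1$ and $\vartheta:=\sigma^2/2$. For a unit vector $e\in\C^\alpha$, the variable $\langle e,T_ae\rangle$ is the average of $W$ independent standard exponentials. Chernoff's bound and a finite net of unit vectors show that the average $\bar V$ of any $j$ of the $V_a$ satisfies
\begin{align}
\Prob(\|\bar V\|>x)&\le Ce^{-cWj\min\{x^2,x\}}&&(x>0),\label{bern}\\
\Prob(\|\bar V\|>x)&\le C_\eps e^{-(1-\eps)Wjx^2/2}&&(0<x\le c_\eps).\label{bern2}
\end{align}
Since $\|H\|\le1+\max_a\|V_a\|$, the bound \eqref{crude} for $\kappa\ge1$ follows from \eqref{bern}. From now on let $\kappa\le1$. At the cost of an event of probability $C_\eps\ell e^{-c_\eps W}$, we may assume that $\max_a\|V_a\|$ is smaller than any given constant $c_\eps$.

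The spectrum of $S$ lies in $[1-2\sigma^2,1]$, so the negative eigenvalues of $H$ are then larger than $-1$. If $\|H\|>1+\kappa$, there is therefore a unit vector $u=(u_a)$ with $\langle u,Su\rangle\ge(1+\kappa)\langle u,T^{-1}u\rangle$. Put $y^2:=\sum_a\|u_{a+1}-u_a\|^2$. Then $\langle u,Su\rangle=1-\vartheta y^2$. Using $T^{-1}\ge1-V$ we get
\[
(1+\kappa)\langle u,Vu\rangle\ge\kappa+\vartheta y^2 .
\]

Divide the circle into cells with between $b$ and $2b$ blocks, where $1\le b\le\ell$. Let $\bar V_a$ be the average of $V$ over the cell containing $a$, and let $q_a:=\|\bar V_a\|$. Write $V_a-\bar V_a=U_a-U_{a-1}$, where $U$ vanishes at the last block of each cell. By \eqref{bern}, the quantity $\mathcal U:=\max_a\|U_a\|$ satisfies
\begin{equation}\label{Ubound}
\Prob(\mathcal U>x)\le C\ell e^{-cW\min\{x^2/b,\,x\}}.
\end{equation}
Summation by parts gives $|\langle u,(V-\bar V)u\rangle|\le2\,\mathcal Uy$. Hence
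\begin{equation}\label{key}
(1+\kappa)\Bigl(\sum_aq_a\|u_a\|^2+2\,\mathcal Uy\Bigr)\ge\kappa+\vartheta y^2 .
\end{equation}
In particular $\max_aq_a\ge\kappa/4$ or $\mathcal U\ge c\sqrt\kappa$. With $b=\min\{\ell,\lceil\kappa^{-1/2}\rceil\}$, the bounds \eqref{bern} and \eqref{Ubound} now give \eqref{crude}.

For \eqref{sharp}, fix a small $\eps>0$ and take $b=\lceil\eps^4\kappa^{-1/2}\rceil$. By \eqref{Ubound} we have $\mathcal U\le\eps\sqrt\kappa$, except with probability $C\ell\exp(-cW\kappa^{3/2}/\eps^2)$. Put $Q:=\sum_a(q_a-\eps\kappa)_+^2$. Then \eqref{key} and the Cauchy--Schwarz inequality imply
\begin{equation}\label{CS}
Q\sum_a\|u_a\|^4\ge(1-C\eps)(\kappa+\vartheta y^2)^2 .
\end{equation}
We claim that
\begin{equation}\label{nagy}
\sum_a\|u_a\|^4\le(1+C\eps)\frac y{\sqrt3}+\frac{C_\eps}\ell\qquad\text{if }y\le\eps .
\end{equation}
Let $f$ be the piecewise linear interpolation of $a\mapsto\|u_a\|$ on the circle. Then $\|f\|_2\le1$, $\|f'\|_2\le y$ and $\|f\|_\infty^2\le\ell^{-1}+2y$. The left side of \eqref{nagy} differs from $\int f^4$ by at most $\int|(f^4)'|\le4\|f\|_\infty^2y$. The function $f_0:=f-\min f$ has a zero, so we may cut the circle there and extend $f_0$ by zero to $\R$. The sharp inequality of Sz.-Nagy \cite{N} states that
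\[
\|f_0\|_4^4\le3^{-1/2}\|f_0\|_2^3\|f_0'\|_2 .
\]
Since $\min f\le\ell^{-1/2}$, we have $\|f\|_4\le\|f_0\|_4+\ell^{-1/4}$. This proves \eqref{nagy}.

Recall that $\ell^{-1}=o(\sqrt\kappa)$. The function $\sqrt3(\kappa+\vartheta y^2)^2/y$ is minimal at $y^2=\kappa/(3\vartheta)$. So \eqref{CS} and \eqref{nagy} give
\begin{equation}\label{Qlower}
Q\ge(1-C\eps)\frac{16}3\sqrt\vartheta\,\kappa^{3/2}=(1-C\eps)\frac2WI(\kappa/2).
\end{equation}
If $y>\eps$, then \eqref{CS} gives $Q\gtrsim\eps^4\gg\kappa^{3/2}$, so \eqref{Qlower} holds in that case too.

Finally, the values of $q$ on different cells are independent. For a cell with $j$ blocks, \eqref{bern2} gives
\[
\E\Bigl[e^{(1-2\eps)Wj(q-\eps\kappa)_+^2/2};\ q\le c_\eps\Bigr]\le1+C_\eps e^{-c_\eps W\kappa^{3/2}} .
\]
As $W\kappa^{3/2}\gg\log\ell$, the product over all cells is at most $2$. By Markov's inequality, the event that \eqref{Qlower} holds and $\max_aq_a\le c_\eps$ has probability at most $2e^{-(1-C\eps)I(\kappa/2)}$. The events discarded above have smaller probability when $\eps$ is small. Letting $\eps\to0$ proves \eqref{sharp}.
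\end{proof}

\section{Localization}\label{sec loc}

It remains to prove Proposition~\ref{prop loc}. We return to the setting \eqref{regime}, with boxes of $\ell=W^{13}$ blocks. We write $\delta=\delta_N$ and
\[
Y:=\psi(X),\qquad Y':=\max_i\psi(X_{B_i}),\qquad\eta:=W^{-2}.
\]
For a vector $v=(v_a)$ we use the norm $|v|_\infty:=\max_a\|v_a\|$, and $P_a$ denotes the projection onto the block $a$.

\begin{proof}[Proof of Proposition~\ref{prop loc}]
\emph{Step 1: reduction to a one-sided bound.} Write $X=X_0+X_1$, where $X_0$ keeps the entries of the matrices $X_{B_i}$ and is zero elsewhere. The matrix $X_1$ is independent of $X_0$, and its law is invariant under multiplication by a phase. Since $\zeta\mapsto\psi(X_0+\zeta X_1)$ is subharmonic, we get $\E Y\ge\E\psi(X_0)\ge\E Y'$. Hence $\E|Y-Y'|\le2\E(Y-Y')_+$. Both $|Y|$ and $|Y'|$ are at most $\|X\|$. By the Cauchy--Schwarz inequality it is enough to prove
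\begin{equation}\label{onesided}
\Prob(Y>Y'+\eta)\lesssim W^{-4}.
\end{equation}

\emph{Step 2: bad blocks are rare.} Put
\[
r:=1+\tfrac34\delta,\qquad k:=\bigl\lceil4\sigma W\sqrt{3\delta/4}\,\bigr\rceil\le W .
\]
Call a block $a$ \emph{bad} if $\|P_aX_J^k\|>r^k/(10k)$ for some arc $J$ with $a\in J\subset[a-k,a+k]$. Otherwise call it \emph{good}. A path of length $k$ from $a$ stays in $[a-k,a+k]$. So if $a$ is good and $B\ni a$ is an arc or the whole circle, then for every $v$
\begin{equation}\label{good}
\|P_aX_B^kv\|\le\tfrac14r^k\max_{|b-a|\le k}\|v_b\| .
\end{equation}

We have $2k\log r-\Lambda(k)=(1+O(\delta))I(\frac34\delta)+O(1)$ and $I(\frac34\delta)>0.64\log N$. By \eqref{upper}, Markov's inequality and a union bound over the at most $(k+1)^2$ arcs $J$,
\[
\Prob(a\text{ is bad})\le N^{-3/5}
\]
if $C_0$ is large. These events are independent for blocks more than $2k$ apart. Theorem~\ref{thm tail}(2) also gives $\Prob(\psi(X_{B_i})>1+\frac45\delta)\ge N^{-3/4}$, while $m\ge N^{9/10}$. Consequently, outside an event of probability $O(N^{-1/10})=O(W^{-4})$, the following hold:
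\begin{enumerate}
\item[(a)] no two bad blocks are at a distance in $(2k,2\ell]$;
\item[(b)] $\|X_{ab}\|\le3$ for all $a,b$;
\item[(c)] $Y'\ge1+\frac45\delta$.
\end{enumerate}

\emph{Step 3: decay of the eigenvector.} Let $\lambda$ be an eigenvalue of $X$ at which $Y$ is attained. Let $v$ be an eigenvector with $|v|_\infty=\|v_{a_0}\|=1$. The law of $(Y,Y')$ does not change if all boxes are shifted along the circle, and $a_0$ does not depend on the boxes. Put $\ell':=W^9$. Averaging over the $L$ shifts, we may assume that
\begin{enumerate}
\item[(d)] $a_0$ lies in a box $B$, at distance at least $\ell'$ from its complement,
\end{enumerate}
at the cost of probability $2\ell'/\ell+\ell/L\lesssim W^{-4}$.

Assume (a)--(d) and $Y>Y'$. Then $r+\eta\le|\lambda|\le9$. Since $\lambda^kv=X^kv$, the bound \eqref{good} gives
\[
\|v_a\|\le\tfrac14\max_{|b-a|\le k}\|v_b\|\qquad\text{for every good }a .
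\]
In particular $a_0$ is bad. By (a) and (d), the two blocks adjacent to $B$ are at distance at least $\ell'/2$ from every bad block. Iterating the last inequality shows that $\|v_b\|\le4^{-\lfloor\ell'/(2k)\rfloor}$ at these two blocks. The restriction $v_B$ of $v$ to $B$ therefore satisfies
\begin{equation}\label{quasi}
|v_B|_\infty=1,\qquad|(\lambda-X_B)v_B|_\infty\le e^{-cW^8}.
\end{equation}

\emph{Step 4: stability of the eigenvalue.} As $X_B$ is not normal, \eqref{quasi} alone does not produce an eigenvalue near $\lambda$. We use that the bad part of $B$ has small dimension. In this step operator norms refer to $|\cdot|_\infty$. Let $P$ be the projection onto the blocks within distance $2k$ of $a_0$. Its rank is $O(W^2)$, and by (a) all other blocks of $B$ are good.

For $|z|\ge r$ put $A:=z^{-k}X_B^k$. Then $\|A\|\le9^k$ by (b), and $\|(1-P)A\|\le\frac14$ by \eqref{good}. Hence $R:=(1-(1-P)A)^{-1}$ has norm at most $4/3$, and
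\[
1-A=(1-PAR)R^{-1},\qquad(z-X_B)^{-1}=(1-A)^{-1}\sum_{j<k}z^{-j-1}X_B^j .
\]
Let $D(z)$ be the determinant of $1-PARP$ on the range of $P$. It is holomorphic for $|z|>r$, and $D(\infty)=1$. The matrix $1-PARP$ has size $O(W^2)$ and norm $e^{O(W)}$, so $D$ and its cofactors are bounded by $e^{O(W^3)}$. Moreover
\[
(1-PAR)^{-1}=1+P(1-PARP)^{-1}PAR .
\]
By Cramer's rule there is thus a constant $C_1$ such that $u(z):=C_1W^3-\log|D(z)|$ satisfies
\[
u(z)\ge0,\qquad\log\|(z-X_B)^{-1}\|\le u(z)\qquad\text{for }|z|>r .
\]
The function $u$ is superharmonic in $\{|z|>r\}\cup\{\infty\}$. Its averages over circles centred at the origin are therefore at most $u(\infty)=C_1W^3$. It follows that $\int_{r<|z|<10}u\,d^2z\lesssim W^3$.

Suppose that $X_B$ has no eigenvalue within distance $\eta$ of $\lambda$. Then $\log\|(z-X_B)^{-1}\|$ is subharmonic in the disc $|z-\lambda|<\eta$, and so
\[
\log\|(\lambda-X_B)^{-1}\|\le\frac1{\pi\eta^2}\int_{|z-\lambda|<\eta}u\,d^2z\lesssim W^7 .
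\]
For large $W$ this contradicts \eqref{quasi}. Hence $X_B$ has an eigenvalue within $\eta$ of $\lambda$, and $Y'\ge Y-\eta$. This proves \eqref{onesided}, and completes the proof of Proposition~\ref{prop loc} and of Theorems~\ref{thm gumbel} and~\ref{thm poly}.
\end{proof}

\end{document}
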